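# Principal components and variable selection in mixtures of product distributions: the exponent is $k^{2/3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation, in total variation, of a mixture of $k$ product distributions on $\{0,1\}^p$, without separation or rank conditions. The best known algorithm takes time $p^{O(k^2)}$, and the best known statistical query lower bound is $p^{\Omega(\sqrt k)}$. We close this gap. Let $m(k)$ be the smallest $m$ such that $m$-wise independence forces mutual independence in every such mixture. For fixed $k$ and fixed small error, we give an algorithm with running time $p^{m(k)+O(1)}$, and we show that the statistical query complexity is $p^{m(k)+O(1)}$. We then prove that $m(k)$ is of order $k^{2/3}$. The algorithm rests on a factor approach: each class mean is approximated by a combination of principal components plus a sparse vector, and only the sparse part requires a search. Both bounds on $m(k)$ come from real algebraic curves.

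## 1. Introduction

Our subject is the latent class model

$$P=\sum_{c=1}^k\pi_cP_{\mu_c},\tag{1.1}$$

where $\pi$ is a probability vector and $P_\mu$ is the product distribution on $\{0,1\}^p$ with mean $\mu\in[0,1]^p$. From independent observations of $P$ we want to compute a distribution within total variation distance $\varepsilon$ of $P$. The number of classes $k$ is fixed and $p$ is large. A sample of size nearly linear in $p$ suffices, so the question is how the computing time grows with $p$.

One line of work aims at the parameters of (1.1); see Allman, Matias and Rhodes (2009), Jain and Oh (2014) and Gordon et al. (2024). It relies on assumptions of two kinds:

- The class means, or suitable products of their coordinates, are linearly independent.
- Sufficiently many coordinates separate the classes by a margin.

A second line, going back to Kearns et al. (1994), makes no assumptions and aims at the distribution. The case $k=2$ was treated by Freund and Mansour (1999). For general $k$, the best results we know are the following:

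- Feldman, O'Donnell and Servedio (2008) need time $(p/\varepsilon)^{O(k^3)}$. Chen and Moitra (2019) reduce the exponent to $O(k^2)$.
- Chen and Moitra (2019) show that statistical query algorithms need $p^{\Omega(\sqrt k)}$. Their example is a mixture in which about $\sqrt k$ coordinates are dependent although all proper subsets are independent.

The true exponent has remained open. We show that it is of order $k^{2/3}$, which improves both bounds.

The idea behind the algorithm comes from regression. Kneip and Sarda (2011) split a predictor into a common and a specific part, $X=W+Z$. They represent the first by a few principal components and reserve variable selection for the few coordinates with a specific effect. Model (1.1) has this structure: $W$ is the mean of the latent class, and the coordinates of $Z$ are uncorrelated. We find that, apart from $k$ unknown coordinates, each class mean is close to a space spanned by principal components. The common part can be fitted at a cost whose exponent does not depend on $k$. The cost of selecting the specific coordinates depends on how large a set of coordinates can hide its dependence from all its proper subsets. Determining this size is the main mathematical task.

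Section 2 fixes notation. Section 3 introduces the augmented representation and the estimator. Section 4 determines the order of hidden dependence, and Section 5 gives the matching complexity bounds. Proofs are in the Appendix.

## 2. The setup

We write $C$ for absolute constants and $C_k,c_k$ for positive constants depending only on $k$. Their values may change from line to line. Put

$$h^2(a,b)=(\sqrt a-\sqrt b)^2+(\sqrt{1-a}-\sqrt{1-b})^2,\qquad D_I(\mu,\nu)=\sum_{j\in I}h^2(\mu_j,\nu_j).$$

The function $D_I$ is convex, $\sqrt{D_I}$ satisfies the triangle inequality, and $(a-b)^2\le h^2(a,b)\le2|a-b|$. The marginals of $P_\mu$ and $P_\nu$ on $I$ have total variation distance between $1-e^{-D_I/2}$ and $\sqrt{D_I}$.

A *statistical query* algorithm (Kearns, 1998) sees $P$ only through expectations of $[-1,1]$-valued functions, each given up to a tolerance $t$. If it makes $q$ queries, its *cost* is $q/t^2$.

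For real random variables $v_1,\dots,v_m$ write $v_S=\prod_{j\in S}v_j$. Define $m(k)$ as the largest $m$ for which there are such variables, on a probability space with at most $k$ points, with

$$\mathbb Ev_S=0\quad(\emptyset\ne S\subsetneq[m]),\qquad\mathbb Ev_{[m]}\ne0.\tag{2.1}$$

Thus, for any number of variables on $k$ points, if $\mathbb Ev_S=0$ for $1\le|S|\le m(k)$, then this holds for all nonempty $S$. Taking $v_j(c)=\mu_{cj}-\mathbb EX_j$ gives the description in the abstract.

We need one elementary bound. A statement of this kind also underlies the algorithm of Chen and Moitra (2019).

**Proposition 1.** *Let $\Delta$ be a real linear combination of $r$ product distributions on $\{0,1\}^N$, and let $\nu\in[0,1]^N$. If $|\int\prod_{j\in T}(x_j-\nu_j)\,d\Delta|\le t$ whenever $|T|<r$, then $\|\Delta\|_1\le(5N)^{r-1}t$.*

## 3. The augmented representation

### 3.1. Approximation by principal components

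Split $[p]$ uniformly at random into $A$ and $B$. The matrix $\Gamma=(\mathbb EX_iX_j)_{i\in A,j\in B}$ has rank at most $k$. Given an estimate $\widehat\Gamma$, let $\mathcal S\subset\mathbb R^p$ be spanned by the constant vector and the $k$ leading left and right singular vectors of $\widehat\Gamma$, padded with zeros. Then $\dim\mathcal S\le2k+1$.

**Theorem 1.** *There is a set $E\subset[p]$ with $|E|\le k$, depending only on the mixture, such that the following holds with probability at least $4^{-k}$ over the split. Let $L\ge1$, $0<\zeta\le1/10$ and $\|\widehat\Gamma-\Gamma\|\le\zeta^2/(9kL)$. Then for every class with $\pi_c\ge1/L$ there is $u_c\in\mathcal S$ with $\|u_c\|_2\le6\sqrt k\,pL/\zeta$ and*

$$2\zeta\le u_{cj}\le1-2\zeta,\qquad|u_{cj}-\mu_{cj}|\le4\zeta\qquad(j\notin E).$$

So $\mu_c$ is, up to a small error, a vector of $\mathcal S$ plus a $k$-sparse vector. No eigenvalue gap is needed. Trying all sets $E$ would cost $p^k$, and the estimator avoids this.

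### 3.2. Estimation

Let $L\ge\max(C_k,\log p)$ and $\tau=L^{-a}$, where the integer $a=a(k)$ is fixed in the proof. Put

$$\gamma_k=1,\qquad\gamma_{l-1}=(\tau\gamma_l^k/L^4)^2,\qquad\eta=\gamma_0,\qquad\zeta=\eta/p.$$

Then $\eta=L^{-a'}$ for some $a'=a'(k)$. We work under an assumption that will be removed by trying $k+1$ values of $L$.

**(A.1)** Every class is either *heavy*, $\pi_c\ge1/L$, or *light*, $\pi_c\le\eta$.

One *trial* consists of five steps. To "guess" means to choose uniformly at random.

1. *Components.* Compute $\mathcal S$ with the accuracy required in Theorem 1.

2. *Common parts.* Guess the number of heavy classes, and choose $R\subset[p]$ uniformly at random. Let
$$\mathcal C=\{u\in\mathcal S:\ \|u\|_2\le2pL^2/\zeta,\ \ \zeta\le u_j\le1-\zeta\text{ for }j\in R\}.$$
For each heavy class $c$, take a fresh observation $x$ and draw $u\in\mathcal C$ with density proportional to $P_u(x_R)^{1/2}$. Round $u$ to a fixed grid in $\mathcal S$, with error at most $\zeta$, and truncate its coordinates to $[0,1]$. Call the result $\nu_c$.

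3. *Grouping.* Start with singleton groups and $J=\emptyset$. At stage $l=1,2,\dots$, look for $c,c'$ in different groups with
$$\sum_{j\notin J}\min\{h^2(\nu_{cj},\nu_{c'j}),\gamma_l\}<L^4\gamma_l.$$
If there is such a pair, merge its groups and add to $J$ all $j$ with $h^2(\nu_{cj},\nu_{c'j})\ge\gamma_l$. Otherwise stop. Let $l\le k$ be the final stage. Form disjoint bins $B_{c'}$, one for each heavy class, by placing each $j\notin J$ independently in any given bin with probability $L^{-3}$.

4. *Selection.* For each group $g$ fix $c\in g$. For $c'\notin g$ let $\psi_{c'}(x)$ indicate that $x_{B_{c'}}$ is more likely under $\nu_c$ than under $\nu_{c'}$. By simulation, find $a_{c'}$ and $b_{c'}$ within $\eta$ of its means under $\nu_{c'}$ and $\nu_c$, respectively. Put
$$\phi=\prod_{c'\notin g}\frac{\psi_{c'}-a_{c'}}{b_{c'}-a_{c'}},\qquad Z(T)=\mathbb E\Big[\phi(X)\prod_{j\in T}(X_j-\nu_{cj})\Big].$$
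Start with $K_g=\emptyset$. Estimate $Z(T)$ within $\tau/4$ for all $T$ that avoid the bins and satisfy $|T|\le2k$ and $1\le|T\setminus K_g|\le m(k)$. If some estimate exceeds $\tau$ in absolute value, add that $T$ to $K_g$ and repeat.

5. *Specific parts.* Guess the weights on a grid of mesh $L^{-6}$. For each class of group $g$, take the mean $\nu_c$ outside $K_g$. On $K_g$, guess a subset of size at most $k$ and grid values on it. On the rest of $K_g$, guess a point of an $L^{-6}$-net for the restriction of $\mathcal S$, intersected with the unit cube. Return this mixture.

The trial is abandoned if $\mathcal C$ contains no ball of radius $\zeta$ in $\mathcal S$, if some $b_{c'}-a_{c'}<\gamma_l/8$, or if some $|K_g|>L^5$.

The density in Step 2 is a fractional posterior, as in Walker and Hjort (2001). The weight $\phi$ isolates one group, within which the common factors are nearly constant. It plays the role that projecting out principal components plays in the regression problem.

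## 4. Hidden dependence: theoretical results

Only Step 4 has a cost whose exponent in $p$ depends on $k$. The next theorem determines this exponent up to constants.

**Theorem 2.** *There are absolute constants $c,C>0$ such that $ck^{2/3}\le m(k)\le Ck^{2/3}$ for all $k$.*

The power $2/3$ has a geometric source. A smooth plane curve of degree $\kappa$ has genus of order $\kappa^2$, and at a general point no nonconstant function has its only pole there with order at most the genus. This gives an example with $m\asymp\kappa^2$ and $k\asymp\kappa m$.

For the converse we extract from any example a commutative algebra of dimension $O(k/m)$ over $\mathbb R(z)$, which takes the place of the curve. This step is related to flat extensions of moment matrices (Curto and Fialkow, 1996) and to the curves attached to commuting operators by Livšic et al. (1995).

The estimator needs a stable version of the defining property of $m(k)$.

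**Proposition 2.** *Let $K\subsetneq T$ with $|T|\le2k$. Let $w_1,\dots,w_k\in[0,1]$ and $\mu_1,\dots,\mu_k,\nu\in[0,1]^T$, and put $Z_0(U)=\sum_cw_c\prod_{j\in U}(\mu_{cj}-\nu_j)$. If $|Z_0(U)|\le t$ for all $U\subset T$ with $1\le|U\setminus K|\le m(k)$, then $|Z_0(T)|\le C_kt^{1/c_k}$.*

## 5. Theoretical properties of the estimator

**Proposition 3.** *Under (A.1), a trial returns a mixture within total variation distance $C_k/L$ of $P$ with probability at least $L^{-c_k}$. Its running time is at most $L^{c_k}p^{m(k)+C}$.*

Repeating trials and selecting among their outputs gives the main result.

**Theorem 3.** *For every $k$ there is an algorithm with the following property. Given observations from any mixture (1.1), with $p\ge3$, it returns with probability at least $0.9$ a mixture of at most $k$ products within total variation distance $\varepsilon$ of $P$. Its running time is at most*

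$$C_k\Big(\frac{\log p}{\varepsilon}\Big)^{c_k}p^{m(k)+C}\ \le\ C_k'\,\varepsilon^{-c_k}\,p^{O(k^{2/3})}.$$

*There is also a statistical query algorithm whose cost obeys the same bound.*

**Theorem 4.** *For every $k$ there is $\varepsilon_k>0$ such that any statistical query algorithm that estimates all mixtures (1.1) within $\varepsilon_k$, with probability at least $2/3$, has cost at least $\frac23\binom p{m(k)}-1$. For fixed $k$ this is $p^{\Omega(k^{2/3})}$.*

**Remark 1.** The exponents in Theorems 3 and 4 differ by an absolute additive constant. The hard distributions are sparse parities with constant noise. Under the usual conjecture that detecting a noisy parity of $m$ variables takes time $p^{\Omega(m)}$, the order $k^{2/3}$ is therefore optimal for all algorithms.

**Remark 2.** The results concern the exponent of $p$. The exponent $c_k$ of $1/\varepsilon$ is large and has not been optimized. When $\varepsilon$ is an inverse power of $p$, the earlier algorithms may be faster.

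## Appendix

**Proof of Proposition 1.** We use induction on $r$, the case $r=1$ being clear. Let $\Delta=\sum_cw_cP_{\mu_c}$. Replacing one coordinate at a time gives

$$\Delta=\Big(\sum_cw_c\Big)P_{\mu_1}+\sum_{j=1}^N\Delta_j\otimes(\delta_1-\delta_0)\otimes P_{\mu_1}^{>j},\qquad\Delta_j=\sum_cw_c(\mu_{cj}-\mu_{1j})P_{\mu_c}^{<j}.$$

Each $\Delta_j$ has $r-1$ terms, and its moments of order less than $r-1$ are at most $2t$ in absolute value. Hence $\|\Delta\|_1\le t+4N(5N)^{r-2}t\le(5N)^{r-1}t$. ∎

**Proof of Theorem 1.** We use maximum-volume bases, as do Feldman, O'Donnell and Servedio (2008) and Chen and Moitra (2019). Let $y_j=(\sqrt{\pi_c}\mu_{cj})_c\in\mathbb R^k$, so that $\Gamma_{ij}=\langle y_i,y_j\rangle$. Let $E$ index a maximum-volume basis of the span of the $y_j$. By Cramer's rule, every $y_j$ is a combination of this basis with coefficients in $[-1,1]$. Choose $E'$ in the same way for the $y_j$ with $j\notin E$. With probability at least $4^{-k}$ we have $E\subset A$ and $E'\subset B$.

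Put $\xi=\zeta^2/(9kL)$. We have $\mu_{cj}=\langle y_j,e\rangle$ for a vector $e$ with $\|e\|_2\le\sqrt L$. Let $Y$ have rows $y_i$, $i\in E$. Splitting $e$ along the singular values of $Y$ above and below $\sqrt\xi$ gives

$$e=Y^Tb+e',\qquad\|b\|_2\le\sqrt{L/\xi},\qquad\|Ye'\|_2\le\sqrt{L\xi}.$$

For $j\in B$, it follows that $\mu_{cj}$ is within $\sqrt{kL\xi}$ of $\sum_{i\in E}b_i\Gamma_{ij}$. The rank $k$ truncation of $\widehat\Gamma$ is within $2\xi$ of $\Gamma$, and substituting it adds at most $2\sqrt{L\xi}$. The total error is at most $\zeta$.

The same argument with $E'$ treats $j\in A\setminus E$. This gives $u^*\in\mathcal S$ within $\zeta$ of $\mu_c$ outside $E$, and each of its two halves has norm at most $p\sqrt{L/\xi}$. Take $u_c=3\zeta\mathbf 1+(1-6\zeta)u^*$. ∎

**Proof of Theorem 2, lower bound.** Let $q\ge2$. A small generic real perturbation of $\prod_{r=1}^q(x^2+y^2-r^2)$ defines a smooth complex projective curve $\mathcal X$ of degree $2q$, whose real points form $q$ nested ovals in the affine plane. Its genus is $m=(2q-1)(q-1)$.

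A smooth curve of genus $m$ has only finitely many Weierstrass points. At any other point $w$, a rational function with no poles except one of order at most $m$ at $w$ is constant. Choose such a $w$ on the innermost oval.

Take $m$ distinct real lines $\ell_j=0$, each through $w$ and a point inside the innermost oval. Each line meets every oval at least twice. By Bézout's theorem it meets $\mathcal X$ transversally in exactly $2q$ real points. Let $\mathcal X^\circ$ be the set of real points of $\mathcal X$ on none of the lines. Fix $o\in\mathcal X^\circ$ and put

$$v_j=\frac1{\ell_j}-\frac1{\ell_j(o)},\qquad\mathcal A=\operatorname{span}_{\mathbb R}\{v_S:S\subset[m]\}.$$

Functions in $\mathcal A$ have a pole of order at most $m$ at $w$, at most simple poles at the other intersection points, and no further poles. Hence $\dim\mathcal A\le2qm+1$.

Suppose $F\in\mathcal A$ is nonnegative on $\mathcal X^\circ$. A simple real pole would force a change of sign, so $F$ can have a pole only at $w$. Therefore $F$ is constant. By duality, the convex cone generated by the evaluations at points of $\mathcal X^\circ$ has closure $\{\Lambda\in\mathcal A^*:\Lambda(1)\ge0\}$. It thus contains every $\Lambda$ with $\Lambda(1)>0$.

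Let $\Lambda(F)$ be $F(o)$ plus the coefficient of the pole of order $m$ of $F$ at $w$. Then $\Lambda(1)=1$, $\Lambda(v_S)=0$ for $\emptyset\ne S\subsetneq[m]$, and $\Lambda(v_{[m]})\ne0$. By Carathéodory's theorem, $\Lambda$ is the expectation under a probability measure on at most $2qm+1\le4q^3$ points. So $m(4q^3)\ge(2q-1)(q-1)$. The bound follows because $m(k)\ge1$ is nondecreasing. ∎

**Proof of Theorem 2, upper bound.** Let (2.1) hold for a probability $\pi$ on at most $k$ points of positive mass, with $m\ge3$. The $v_j$ are nonzero and orthogonal, so $\kappa=k/m\ge1$. We assume $m\ge C_0\kappa^2$, with $C_0$ a large absolute constant, and derive a contradiction. This will prove $m^3\le Ck^2$.

We use three classical facts.

- The kernel of a rank $n$ matrix with entries affine in $z$ has a polynomial basis whose degrees sum to at most $n$ (Kronecker; see Forney, 1975).
- Every vector bundle on the projective line is a sum of line bundles $\mathcal O(a)$.
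- For such a bundle, $h^0(\mathcal E)-\dim\operatorname{Hom}(\mathcal E,\omega)=\deg\mathcal E+\operatorname{rank}\mathcal E$, where $\omega\cong\mathcal O(-2)$ is the bundle of differentials (Riemann–Roch).

We work over $\mathbb R$. A *place* is a real number, a pair of conjugate complex numbers, or $\infty$.

*Step 1: preparation.* Add a point $o$ with all $v_j(o)=0$, and put $\alpha=\pi-\delta_o$. This signed measure has exactly one negative atom, and $\int v_S\,d\alpha\ne0$ only for $S=[m]$. From now on, functions live on the enlarged space. Let $A_I=\operatorname{span}\{v_S:S\subset I\}$.

Repeatedly discard a set $I$ of remaining indices with $|I|\le m/8$ and $\dim A_I>1+4\kappa|I|$. The spans of the nonconstant monomials of the discarded sets are pairwise orthogonal in $L^2(\pi)$. Hence at most $m/4$ indices are discarded, and on the rest

$$\dim A_I\le1+4\kappa|I|\qquad(|I|\le m/8).\tag{P.1}$$

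Let $\lambda$ be $\alpha$ multiplied by all discarded $v_j$. While some remaining $v_j$ takes one value $z_0$ at more than $m/100$ atoms of $\lambda$, multiply $\lambda$ by $v_j-z_0$ and discard $j$. This happens at most $200\kappa$ times. We obtain a set $M_1$ with $|M_1|\ge m/2$ and two properties. For $S\subset M_1$, we have $\int v_S\,d\lambda\ne0$ exactly when $S=M_1$. Every level set of every $v_j$, $j\in M_1$, contains at most $m/100$ atoms of $\lambda$.

*Step 2: commuting operators.* Fix $y$ larger than all values of all $v_j$, and put $s_j=1/(y-v_j)>0$. Let $\mathbb F=\mathbb R(z)$, and let $B_I$ be the $\mathbb F$-span of the functions $s_S$, $S\subset I$. Given a pivot $j_0\in M_1\setminus I$, write $v=v_{j_0}$, and write $f\equiv_If'$ if $f-f'\in(z-v)B_I$. Since $B_I=s_I\cdot(A_I\otimes\mathbb F)$, the space $B_I$ has dimension

$$\dim A_{I\cup\{j_0\}}-\dim A_I$$

modulo $\equiv_I$.

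Put $\delta=64\kappa$ and $b_0=\lceil\delta\rceil$. By (P.1) and telescoping, there is $b\in[b_0,2b_0)$ for which this dimension has mean at most $8\kappa$, for a random pivot and a random $b$-set $J\subset M_1\setminus\{j_0\}$. It exceeds $\delta$ with probability at most $1/8$.

Order $J$ at random, pick $j\in J$ at random, and let $I$ be the set of its predecessors. The spaces $B_I$ increase along the order. So $s_jB_I\subset B_I+(z-v)B_J$ fails with probability at most $8\kappa/b\le1/8$. We may therefore fix $j_0$, $I$ and $J\setminus\{j\}$ so that neither bad event occurs for at least three quarters of the possible $j$. Add one such $j$ to $J\setminus\{j\}$ to form $H$, and let $M$ consist of the others. Then $I\subset H$, $|H|=O(\kappa)$, $|M|\ge m/3$, the space $B_I$ has dimension at most $\delta$ modulo $\equiv_H$, and

$$s_jB_I\subset B_I+(z-v)B_{H\cup\{j\}}\qquad(j\in M).\tag{P.2}$$

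We will delete only $O(\kappa^2)$ further indices from $M$, so $|M|\ge m/4$ throughout.

After at most $\delta$ deletions, $\equiv_{H\cup M}$ and $\equiv_{H\cup M\setminus\{j\}}$ agree on $B_I$ for all $j\in M$. Fix $V$ to be the quotient of $B_I$ by this relation. For $j\in M$ define $T_j[f]=[f']$, where $s_jf\equiv_{H\cup\{j\}}f'$ as in (P.2). This is well defined, because a relation not involving $j$ may be multiplied by $s_j$. For the same reason, if $S\subset M$, then $s_Sf$ is congruent modulo $\equiv_{H\cup S}$ to a representative of $\prod_{j\in S}T_j[f]$, with the factors in any order. In particular, the $T_j$ commute.

Let $Q$ be the span of all $T_S[1]$, $S\subset M$. After $O(\delta^2)$ deletions, $Q$ is unchanged by deleting any $\delta$ more indices. It is then invariant under all $T_j$. So it is a commutative $\mathbb F$-algebra of dimension at most $\delta$, generated by elements that we again denote by $s_j$.

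Build a set $G\subset M$ by adding an index whenever this enlarges the span of the $s_S$, $S\subset G$, in $Q$. Then $|G|\le\delta$. The final span is invariant under all $s_j$ with $j\in M\setminus G$, so it equals $Q$. Remove $G$ from $M$.

The triples $(f,f',f'')\in B_G\times B_I\times B_{H\cup G}$ with $f-f'=(z-v)f''$ form the kernel of a matrix affine in $z$. Its rank is at most $\dim A_{H\cup G\cup\{j_0\}}=O(\kappa^2)$. Every $f\in B_G$ occurs in such a triple. Hence there are polynomial triples of degrees $d_i$ whose first entries $f_i$ form a basis of $Q$, with

$$d=\sum_id_i=O(\kappa^2).$$

At each point $c$ of the space, $f_i$ and $f_i'$ agree when $z=v(c)$. Call the common value $f_i(c)$.

Let $\tilde\alpha$ and $\tilde\lambda$ be $\alpha$ and $\lambda$ multiplied by the positive function $\prod_{j\in M_1\setminus\{j_0\}}(y-v_j)$. Both annihilate every $s_S$ with $S\subset M_1\setminus\{j_0\}$. Therefore

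$$\theta_\alpha(f)=\int\frac f{z-v}\,d\tilde\alpha,\qquad\theta_\lambda(f)=\int\frac f{z-v}\,d\tilde\lambda$$

respect all the congruences above, and so define functionals on $Q$. Expanding at $z=\infty$ gives

$$\theta_\alpha(s_S)=O(z^{-2}),\qquad\theta_\lambda(s_S)=O(z^{-3})\ \ (S\ne\emptyset),\qquad\theta_\lambda(1)\sim c_0z^{-2},\ \ c_0\ne0.\tag{P.3}$$

*Step 3: positivity.* Let $\mathcal P\cong\bigoplus_i\mathcal O(-d_i)$ be the following bundle with generic fibre $Q$. An element $\sum x_if_i$ is regular at a finite place if all $x_i$ are, and it is regular at $\infty$ if $x_i=O(z^{-d_i})$. For $S\subset M$ consider the symmetric form $\beta_S(f,g)=\theta_\alpha(s_Sfg)\,dz$ on $Q$. By Step 2,

$$\beta_S(f_i,f_l)=\Big(\int\frac{s_Sf_if_l'}{z-v}\,d\tilde\alpha\Big)dz.$$

The numerator is multilinear, since $S$, $G$ and $I$ are disjoint. So by (P.3), $\beta_S$ is regular on $\mathcal P$ at $\infty$. Its only poles are simple poles at the values $z_0$ of $v$, with residue forms

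$$\sum_{c:\,v(c)=z_0}\tilde\alpha(c)\,s_S(c)\,f(c)\,g(c).\tag{P.4}$$

Together, these forms have at most one negative square.

The radicals of the $\beta_S$ are ideals of $Q$ that increase with $S$. Choose $D\subset M$ with $|D|\le\delta$ such that adding any one index does not enlarge the radical $N$ of $\beta_D$. Remove $D$ from $M$. Then each $s_j$, $j\in M$, is invertible on $Q/N$.

Let $\mathcal N\subset\mathcal P$ be the subbundle with generic fibre $N$. Write $\mathcal N\cong\bigoplus_l\mathcal O(-a_l)$, where necessarily $a_l\ge0$. The quotient $\mathcal E=\mathcal P/\mathcal N$ has degree $\sum a_l-d$ and some rank $r$. For a place $x$, let $M_x$ be the set of $j\in M$ for which the characteristic polynomial of $s_j^{-1}$ on $Q/N$ has a coefficient with a pole at $x$. We claim that

$$\sum_la_l+\tfrac12|M_x|\le d+1.\tag{P.5}$$

Put $\beta=\beta_{D\cup M_x}$, which is nondegenerate on $Q/N$. For $j\in M_x$ choose a real $y_j$ such that $\det(s_j^{-1}-y_j)$ has a pole at $x$. The form

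$$\beta\Big(\prod_{j\in M_x}(s_j^{-1}-y_j)f,\ g\Big)$$

is a real combination of forms $\beta_S$ with $S\supset D$. So it has at most a simple pole on $\mathcal E$. Taking determinants gives $\operatorname{ord}_x\det\beta\ge|M_x|-r$.

Diagonalize $\beta$ on $\mathcal E$ over the local ring at $x$, with diagonal entries of orders $e_i\ge-1$. Enlarge $\mathcal E$ to $\mathcal E'$ by allowing a pole at $x$ of order $\max(0,\lfloor e_i/2\rfloor)$ in direction $i$. Then

$$\deg\mathcal E'\ge\deg\mathcal E+\tfrac12|M_x|-r.$$

On $\mathcal E'$, the form $\beta$ has the same poles and, modulo their radicals, the same residue forms.

Evaluate global sections of $\mathcal E'$ at the poles, modulo these radicals. By the residue theorem, the image is totally isotropic for a nondegenerate form with at most one negative square. So the image has dimension at most one. For a section $f$ in the kernel, $\beta(f,\cdot)$ has no poles, and so the kernel embeds in $\operatorname{Hom}(\mathcal E',\omega)$. Riemann–Roch now gives $\deg\mathcal E'+r\le1$, which proves (P.5).

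*Step 4: eigenvalues on the radical.* Let $f$ be a section of $\mathcal N$ near a value $z_0\ne0$ of $v$. Since $\beta_D(f,f)=0$ and the weights in (P.4) are positive there, $f(c)=0$ whenever $v(c)=z_0$. Hence, for $S\subset M$, the map $f\mapsto\theta_\lambda(s_Sf)\,dz$ on $\mathcal N$ has no pole except possibly a simple one at $0$. It is thus an element of $\operatorname{Hom}(\mathcal N,\mathcal O(-1))$, a real space of dimension $\sum a_l\le d+1$.

After at most $d+1$ deletions, the real span of these maps is unchanged by deleting any one index. It is then invariant under composition with each $s_j$. So for each $j\in M$ there is a nonzero polynomial $\chi_j$ with real coefficients such that

$$\theta_\lambda(\chi_j(s_j)f)=0\qquad(f\in N).$$

Over an algebraic closure $\overline{\mathbb F}$, decompose $Q$ into local algebras $Q_\sigma$, on which $s_j$ has the single eigenvalue $\sigma_j$. Consider only those $\sigma$ for which $\theta_\lambda$ does not vanish on $Q_\sigma$. For each place, fix an extension of its valuation to $\overline{\mathbb F}$. There are two cases.

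- If $Q_\sigma\not\subset N\otimes\overline{\mathbb F}$, then $\sigma$ occurs in $Q/N$. So $\sigma_j\ne0$, and $1/\sigma_j$ is integral at $x$ for all $j\in M\setminus M_x$.
- If $Q_\sigma\subset N\otimes\overline{\mathbb F}$, then $\chi_j(\sigma_j)=0$, so every $\sigma_j$ is a complex constant. After $O(\delta^2)$ deletions, each such $\sigma$ has either no nonzero entry on $M$ or at least $2\delta$ of them.

By (P.5), $|M\setminus M_x|\ge2\delta$. Thus every $\sigma$ under consideration either vanishes on all of $M$ or has the following property:

$$\text{at every place, }1/\sigma_j\text{ is integral for at least }2\delta\text{ indices }j\in M.\tag{P.6}$$

*Step 5: contradiction.* Let $e\in Q$ be the idempotent of the largest direct factor on which all $s_j$, $j\in M$, are nilpotent. Choose a maximal $S\subset M$ with $\theta_\lambda(es_S)\ne0$, or $S=\emptyset$ if there is none. Nilpotency gives $|S|<\delta$. Put $\varphi=\theta_\lambda(es_S)\in\mathbb R(z)$.

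Fix a place $x$. For each $\sigma$ satisfying (P.6), take $\dim Q_\sigma$ factors $1-s_j/\sigma_j$ with $1/\sigma_j$ integral at $x$. For each atom $c$ of $\lambda$ with $v(c)=x$, take one factor $1-s_j/s_j(c)$. By (P.6) and the level set bound of Step 1, the indices $j\in M$ can be chosen distinct and outside $S$. The product $g$ of all these factors is multilinear, has constant term one, and has coefficients integral at $x$.

The element $g$ annihilates each $Q_\sigma$ satisfying (P.6). By maximality of $S$,

$$\varphi=\theta_\lambda(egs_S)=\theta_\lambda(gs_S)=\int\frac{g\,s_S}{z-v}\,d\tilde\lambda.$$

If $x$ is finite, the terms with $v(c)=x$ vanish and the others are integral. So $\varphi$ has no finite pole. Taking $x=\infty$, (P.3) gives $\varphi=O(z^{-2})$. Hence $\varphi=0$, and so $S=\emptyset$. But then (P.3) and the constant term of $g$ give $\varphi\sim c_0z^{-2}$, a contradiction. ∎

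**Proof of Proposition 2.** First let $t=0$. For $x\in\{0,1\}^K$, the probability $P_{\mu_c}(X_K=x)$ is a multilinear polynomial in the $\mu_{cj}-\nu_j$, $j\in K$. So under the nonnegative weights $w_cP_{\mu_c}(X_K=x)$, the variables $\mu_{cj}-\nu_j$, $j\in T\setminus K$, have vanishing multilinear moments of orders $1,\dots,m(k)$. By the definition of $m(k)$, those of all positive orders vanish. Multiplying by $\prod_{j\in K}(x_j-\nu_j)$ and summing over $x$ gives $Z_0(T)=0$.

The general case follows from the Łojasiewicz inequality (Bochnak, Coste and Roy, 1998, Section 2.6). It states that if $f,g$ are continuous semialgebraic functions on a compact semialgebraic set, and $g$ vanishes wherever $f$ does, then $|g|^n\le C'|f|$ for some $n$ and $C'$. ∎

**Proof of Proposition 3.** Assume that the conclusion of Theorem 1 holds, that $R\cap E=\emptyset$, and that the number of heavy classes is guessed correctly. This has probability at least $1/C_k$. The body $\mathcal C$ then contains the ball of radius $\zeta$ around each $u_c$.

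*Common parts.* An observation comes from the heavy class $c$ with probability at least $1/L$. In that case the law of $x_R$ is within $4\eta$ of $P_{u_c}$, and we compute under the latter. Let

$$r(u)=\big(P_u(x_R)/P_{u_c}(x_R)\big)^{1/2},\qquad D(u)=D_R(u,u_c),\qquad\mathcal B_t=\{u\in\mathcal C:D(u)\le t\}.$$

Then $\mathbb Er(u)\le e^{-D(u)/2}$ and $\mathbb E(r(u)-1)^2\le D(u)$. Convexity gives $\operatorname{vol}\mathcal B_{t\eta}\le t^{2k+1}\operatorname{vol}\mathcal B_\eta$ for $t\ge1$. Hence

$$\mathbb E\int_{\mathcal C}r\le C_k\eta^{-2k-1}\operatorname{vol}\mathcal B_\eta,\qquad\Pr\Big(\int_{\mathcal B_\eta}r<\tfrac12\operatorname{vol}\mathcal B_\eta\Big)\le4\eta.$$

So the draw lies in $\mathcal B_\eta$ with probability at least $L^{-c_k}$. With probability at least $L^{-c_k}$, this happens for all heavy classes. We use only that the draws lie in $\mathcal B_{4\eta}$, which gives $D_R(\nu_c,\mu_c)\le40\eta$ after rounding.

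The grid does not depend on $R$, and the logarithm of its size is at most $C_kL$. Apply Chernoff's bound to each grid point and each class. Except with probability $e^{-L}$ over $R$, the last inequality implies

$$\sum_{j=1}^p\min\{h^2(\nu_{cj},\mu_{cj})/\eta,\ 1\}\le L^2/k.$$

Thus there is a set $E^*$ with $|E^*|\le L^2$ such that $D_{[p]\setminus E^*}(\nu_c,\mu_c)\le L^2\eta$ for every heavy class.

*Grouping.* Put $F=E^*\cup J$, so that $|F|\le L^5$. Put $\rho=L^3\sqrt{\gamma_{l-1}}=\tau\gamma_l^k/L$. If $c$ represents the group $g$, the triangle inequality gives

$$D_{[p]\setminus F}(\mu_{c''},\nu_c)\le\rho^2\qquad(c''\in g).\tag{P.7}$$

With probability at least $1-C_k/L$, the bins avoid $E^*$ and $D_{B_{c'}}(\nu_c,\nu_{c'})\ge\gamma_l$ for all $c,c'$ in different groups. The second assertion follows from the stopping rule and Chebyshev's inequality. On this event $b_{c'}-a_{c'}\ge\gamma_l/8$, and $|\phi|\le(8/\gamma_l)^k$.

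*Selection.* Within a class, the factors of $\phi$ are independent. Under a class in $g$, each has mean $1+O(\rho/\gamma_l)$. Under a heavy class $c'\notin g$, the factor indexed by $c'$ has mean $O(\rho/\gamma_l)$. Light classes have weight at most $\eta\le\rho$. Therefore, for $T$ avoiding the bins,

$$|Z(T)-Z_0(T)|\le C_k\tau/L,\qquad Z_0(T)=\sum_{c''\in g}\pi_{c''}\prod_{j\in T}(\mu_{c''j}-\nu_{cj}).$$

All required estimates are accurate with high probability, using $L^{c_k}$ observations. If $T\not\subset F$, then $|Z_0(T)|\le\rho$ by (P.7), and $T$ is not selected. So $K_g\subset F$ at all times.

On termination, $|Z_0(T)|\le2\tau$ for every tested $T$. By Proposition 2, $|Z_0(T)|\le C_k\tau^{1/c_k}$ for all $T\subset F$ with $|T|\le2k$ and $T\not\subset K_g$. These constants do not depend on $a$.

Let $\bar\mu_{c''}$ equal $\mu_{c''}$ on $K_g$ and $\nu_c$ elsewhere. Consider the marginal on $F$ of $\sum_{c''\in g}\pi_{c''}(P_{\mu_{c''}}-P_{\bar\mu_{c''}})$. Its moments about $\nu_c$ are $Z_0(T)$ for $T\not\subset K_g$, and zero otherwise. By Proposition 1 its norm is at most $(5L^5)^{2k}C_k\tau^{1/c_k}$. We fix $a$ so that this is at most $1/L$.

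Together with (P.7), this shows that the heavy part of the mixture, with means $\bar\mu_{c''}$, is within $C_k/L$ of $P$. By Theorem 1, one of the $L^{c_k}$ choices in Step 5 is within $C_k/L$ of it.

*Running time.* We use the standard sampling theorem for log-concave densities (Lovász and Vempala, 2007). Let a convex body contain a ball of radius $r_0$ and lie in one of radius $r_1$, and let the log-density have oscillation at most $\Lambda$. Then sampling within total variation $t$ takes time polynomial in the dimension, $r_1/r_0$, $\Lambda$ and $1/t$. So all steps other than Step 4 take time $L^{c_k}p^C$. Step 4 has at most $L^5+1$ rounds, each with at most $L^{c_k}p^{m(k)}$ estimates. ∎

**Proof of Theorem 3.** Let $L_0=C_k\log p/\varepsilon$ and $L_{i+1}=L_i^{a'}$. The $k+1$ intervals $(1/L_{i+1},1/L_i)$, $0\le i\le k$, are disjoint. One of them contains no weight, so (A.1) holds for some $L_i$. Run $L_i^{c_k+1}$ trials for each $i$. With high probability, some output is within $\varepsilon/C$ of $P$.

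Now apply the Scheffé tournament (Devroye and Lugosi, 2001, Chapter 6). Given $N$ distributions that can be sampled and evaluated, one of which is within $\varepsilon'$ of $P$, it returns with high probability one within $O(\varepsilon')$ of $P$. It takes time polynomial in $N$, $p$ and $1/\varepsilon'$, and it uses the data only to estimate probabilities. This proves the first assertion.

Only Step 2 of a trial looks at individual observations. To carry it out by statistical queries, fix a maximal subset of $\mathcal C$ with pairwise $D_R\ge\eta$, and map each draw to its nearest member. Draws in $\mathcal B_\eta$ are mapped into $\mathcal B_{4\eta}$. For members $u\in\mathcal B_{4\eta}$, the sets $u+(\mathcal B_{4\eta}-u)/65$ are disjoint subsets of $\mathcal B_{4\eta}$, by convexity. So there are at most $65^{2k+1}$ such members, and one of them has probability at least $L^{-c_k}$.

The members can be indexed by strings of $C_kL$ bits. The probability of a prefix is the expectation of a $[0,1]$-valued function of one observation. Extending only the prefixes of large probability, as in Kushilevitz and Mansour (1993), finds a list of size $L^{c_k}$ containing that member, at cost $L^{c_k}$. A random element of the list replaces the draw. ∎

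**Proof of Theorem 4.** We follow the standard argument for parities (Kearns, 1998; Chen and Moitra, 2019). Take variables satisfying (2.1) with $m=m(k)$, scaled so that $|v_j|\le1$ and $b=\mathbb Ev_{[m]}>0$. For an $m$-set $S\subset[p]$, give its coordinates the class means $(1+v_j)/2$, and give all other coordinates mean $1/2$. The resulting mixture $P_S$ has density

$$1+b\prod_{j\in S}(2x_j-1)$$

with respect to the uniform distribution. Distinct $P_S$ are at total variation distance $b/2$. Put $\varepsilon_k=b/5$.

Fix the randomness of the algorithm, and answer each query by its expectation under the uniform distribution. By Parseval's identity, each answer is valid for all but $t^{-2}$ of the sets $S$. The resulting output is within $\varepsilon_k$ of at most one $P_S$. Hence, against the oracle that gives the uniform answer whenever it is valid, the average success probability is at most $(q/t^2+1)/\binom pm$. ∎
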